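\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Principal eigenvalue with a large random incompressible drift\\ and the $3/13$ law for the effective diffusivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the operator $\Delta^{\alpha/2}+Ab\cdot\nabla$ in the plane, for $\alpha\in(1,2]$. The drift $b$ is incompressible, and its stream function interpolates independent random values on the triangular lattice. The interpolation may be smooth. We prove that on a domain of size $\ell\to\infty$ the drift raises the principal Dirichlet eigenvalue by an amount comparable with $\ell^{-2}A^{(3\alpha+4)/(3\alpha+7)}$, for all large $A$. For $\alpha=2$ we prove that the effective diffusivity of $\kappa\Delta+b\cdot\nabla$ is comparable with $\kappa^{3/13}$. This establishes, for these flows and without logarithmic corrections, the law predicted by Isichenko, Kalda and their coauthors in 1989.
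\end{abstract}

\section{Introduction}

Our starting point is a theorem on the operator
$$
L_A=\Delta^{\alpha/2}+Ab\cdot\nabla,\qquad 1<\alpha\le2,
$$
where $b$ is a bounded divergence-free vector field. Let $\lambda_A(D)$ be the principal Dirichlet eigenvalue of $-L_A$ on a bounded regular domain $D$. As $A\to\infty$, it tends to the least energy of a normalized first integral of $b$, that is, of a function $w$ which vanishes off $D$ and satisfies $\diver(wb)=0$. Berestycki, Hamel and Nadirashvili \cite{BHN} proved this for $\alpha=2$. Bogdan and Komorowski \cite{BK} proved it for $\alpha<2$, when $D$ is simply connected and $b$ is Sobolev regular.

In a planar flow with many eddies, each eddy carries first integrals. The limit is then finite and describes trapping. To observe transport between the eddies one replaces $D$ by $\ell D$ and lets $\ell\to\infty$ first. For $\alpha=2$ the number $\ell^2\lambda_A(\ell D)$ then converges to the principal eigenvalue of $-\diver(\sigma_A\nabla)$ on $D$, where the matrix $\sigma_A$ is the \emph{effective diffusivity}. For periodic cellular flows $\sigma_A$ grows like $A^{1/2}$ \cite{Ch,FP1,Ko}, and Iyer, Komorowski, Novikov and Ryzhik \cite{IKNR} described the passage between the two regimes.

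The exponent $1/2$ depends on an infinite network of separatrices, which disorder destroys. For a random stream function $\psi$ with short-range correlations, Isichenko, Kalda et al.\ \cite{IK} predicted the growth $A^{10/13}$; see the review \cite{Is}. Equivalently, a small molecular diffusivity $\kappa$ should be enhanced to $\kappa^{3/13}$. The same exponent appears in the theory of inhomogeneous Hall conductors \cite{SH}. Fannjiang and Papanicolaou \cite{FP2} derived it from variational principles, assuming unproved properties of the level lines of $\psi$. We know of no unconditional proof for any random flow.

The prediction rests on the following picture, which we phrase for general $\alpha$. Let $0$ be the level at which $\psi$ percolates. The largest streamlines of level $h$ have diameter $h^{-4/3}$ and length $h^{-7/3}$. The flow runs through them in time $h^{-7/3}/A$, while the noise needs time $h^\alpha$ to cross the layer $\{|\psi|<h\}$. The two times agree when $h=A^{-3/(3\alpha+7)}$, and the enhancement should be the flux $Ah$ carried by this layer.

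We prove this law for the following flows. Let $\TT$ be the triangular lattice with unit edges. Let $\omega_v$, $v\in\TT$, be independent and identically distributed in $[-1,1]$, with median $0$ and a bounded density which is bounded away from zero near $0$. Let $\eta\ge0$ be a Lipschitz function which vanishes outside the hexagon formed by the six triangles at the origin, and satisfies $\sum_v\eta(x-v)=1$. We put
\begin{equation}\label{model}
\psi(x)=\sum_{v\in\TT}\omega_v\,\eta(x-v),\qquad b=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi).
\end{equation}
For instance, $b$ is $C^\infty$ if $\eta=\eta_0/\sum_v\eta_0(\cdot-v)$, where $\eta_0\ge0$ is smooth and is positive exactly for $|x|<3/4$. Our main results are as follows.

\begin{thm}\label{thm1}
Let $b$ be given by \eqref{model}, let $D\subset\RR^2$ be a bounded $C^{1,1}$ domain, let $\alpha\in(1,2]$, and put
$$
\gamma=\frac{3\alpha+4}{3\alpha+7}.
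$$
There are nonrandom $c,C,A_0>0$ such that for each $A\ge A_0$, almost surely,
\begin{align}
\liminf_{\ell\to\infty}\ \ell^2\big[\lambda_A(\ell D)-\lambda_0(\ell D)\big]&\ge cA^\gamma,\label{lower}\\
\limsup_{\ell\to\infty}\ \ell^2\big[\lambda_A(\ell D)-\lambda_0(\ell D)\big]&\le CA^\gamma.\label{upper}
\end{align}
\end{thm}

\begin{thm}\label{thm2}
Let $b$ be given by \eqref{model} and $\alpha=2$. There are $c,C>0$ such that
$$
cA^{10/13}\le e\cdot\sigma_Ae\le CA^{10/13},\qquad A\ge1,\ |e|=1.
$$
Thus the effective diffusivity $\kappa\sigma_{1/\kappa}$ of $\kappa\Delta+b\cdot\nabla$ is comparable with $\kappa^{3/13}$ for $0<\kappa\le1$.
\end{thm}

We use the triangular lattice because the critical exponents of percolation are known there. We make no claim for other random fields, such as Gaussian ones.

As in \cite{FP1,FP2}, our test functions depend on $\psi$ across a boundary layer and vary slowly along it. The main obstacle is that the random layer has no natural coordinates: streamlines of nearby levels split and rejoin on all scales, and they enclose small eddies of all sizes. We use two substitutes. The coordinate across the layer is an exact first integral, obtained from $\psi$ by flattening the small eddies. The coordinate along the layer comes from a first-passage metric. To control that metric we prove that large positive and negative clusters form chains whose consecutive members share long boundaries, and that these chains survive small changes of the level. One construction then gives both bounds, for all $\alpha$.

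Section~\ref{sec:pre} recalls what we need on the eigenvalue, homogenization and percolation. The chains are found in Section~\ref{sec:chain}, and the test functions are built in Section~\ref{sec:test}. Section~\ref{sec:proof} contains the proofs of the theorems.

\section{Preliminaries}\label{sec:pre}

\subsection{Generalities}

We write $x^\perp=(-x_2,x_1)$, and $B(x,r)$ for open discs. A \emph{continuum} is a compact connected set. Constants $c,C$ may depend on $\alpha$, $D$, $\eta$ and the law of $\omega_0$. They never depend on $A$, $\ell$, or the parameters $h$, $r$ used below. The sign $\approx$ means comparability up to such constants. Functions in $H^1_0(D)$ are extended by zero, and $(\cdot,\cdot)$ is the scalar product of $L^2$.

For $0<\beta<2$ let $\nu_\beta(y)=c_\beta|y|^{-2-\beta}$ be the L\'evy density of $\Delta^{\beta/2}$, and let $\cE^\beta$ be its Dirichlet form:
$$
\cE^\beta(u)=\cE^\beta(u,u)=\frac12\iint|u(x)-u(y)|^2\nu_\beta(x-y)\,dx\,dy=\frac1{(2\pi)^2}\int|\xi|^\beta|\hat u(\xi)|^2d\xi.
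$$

Let $\psi_0$ be affine on each lattice triangle, with $\psi_0(v)=\omega_v$. Then $|\psi_0|\le1$ and $|\nabla\psi_0|\le3$. The map $\Theta(x)=\sum_v\eta(x-v)v$ is Lipschitz, commutes with lattice translations, and sends each triangle into itself. The barycentric coordinates of $\Theta(x)$ are the numbers $\eta(x-v)$, so that
$$
\psi=\psi_0\circ\Theta.
$$

\subsection{The principal eigen-pair}\label{sec:eig}

We have $b\cdot\nabla u=-\diver(\psi\nabla^\perp u)$. For a function $U$ we write $U_\ell(x)=U(\ell x)$, and we put $\tau=\ell^{\alpha-2}$. By scaling, $\ell^\alpha\lambda_A(\ell D)$ is the principal eigenvalue on $D$ of
$$
-\Delta^{\alpha/2}+\tau A\diver(\psi_\ell\nabla^\perp\,\cdot\,).
$$
The Green operator $G_\ell$ of this problem is compact on $L^2(D)$ and takes values in $H^1_0(D)$. The function $u=G_\ell F$ satisfies
\begin{equation}\label{weak}
\cE^\alpha(u,v)-\tau A\int\psi_\ell\nabla^\perp u\cdot\nabla v=(F,v),\qquad v\in H^1_0(D),
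\end{equation}
where $\cE^2(u,v)=(\nabla u,\nabla v)$. The principal eigenvalue is the reciprocal of the spectral radius of $G_\ell$, and it has a positive eigenfunction. These facts are classical for $\alpha=2$. For $1<\alpha<2$ see \cite[Sections 3 and 4]{BK}. We recall that the spectral radius is continuous in the operator norm on the set of compact operators.

\subsection{Stationary fields}\label{sec:stat}

A random field $U$ is \emph{stationary} if translating $\omega$ by a lattice vector translates $U$ by the same vector. We denote by $\av U$ the average of $\EE U(x)$ over a period cell. If $\av{|U|}<\infty$, then by the ergodic theorem $\int\zeta U_\ell\to\av U\int\zeta$ almost surely for $\zeta\in C_c(\RR^2)$, and the averages of $|U|$ over $B(0,n)$, $n\ge1$, are almost surely bounded.

Let $\cH$ be the space of stationary fields with $\av{|U|^2+|\nabla U|^2}<\infty$. For $U\in\cH$ and $0<\beta<2$ we put
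$$
[U]_\beta=\frac12\int\av{|U(\cdot+y)-U|^2}\,\nu_\beta(y)\,dy.
$$
This is finite because
\begin{equation}\label{incr}
\av{|U(\cdot+y)-U|^2}\le\min\big\{4\av{|U|^2},\ |y|^2\av{|\nabla U|^2}\big\}.
\end{equation}

\begin{lem}\label{lem:loc}
If $U\in\cH$ and $\zeta\in C_c^\infty(\RR^2)$, then almost surely
$$
\limsup_{\ell\to\infty}\ell^{-\beta}\cE^\beta(\zeta U_\ell)\le2\|\zeta\|_2^2\,[U]_\beta.
$$
\end{lem}
\begin{proof}
The field $\Gamma(x)=\int|U(x+y)-U(x)|^2\nu_\beta(y)dy$ is stationary, with mean $2[U]_\beta$. Splitting the increment of the product gives
$$
\cE^\beta(\zeta U_\ell)\le\ell^\beta\int\zeta^2\Gamma_\ell+C_\zeta\int|U_\ell(y)|^2(1+|y|)^{-2-\beta}dy.
$$
The last integral stays bounded, and the ergodic theorem applies to the first.
\end{proof}

We recall the homogenization theorem for $\alpha=2$ \cite[Chapter 7]{JKO}. For $e\in\RR^2$ there is a unique stationary, square integrable, curl-free field $E$ such that $\av E=e$ and
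$$
J=E-A\psi E^\perp
$$
is divergence-free. The effective diffusivity is the symmetric matrix given by
\begin{equation}\label{sigma}
e\cdot\sigma_Ae=\av J\cdot e=\av{|E|^2}.
\end{equation}
Almost surely, for every $F\in L^2(D)$, the functions $G_\ell F$ converge weakly in $H^1_0(D)$ to the solution of $-\diver(\sigma_A\nabla u)=F$. The operators $G_\ell$ are uniformly bounded from $H^{-1}(D)$ to $H^1_0(D)$, so by Rellich's theorem they converge in norm on $L^2(D)$. Therefore
\begin{equation}\label{homog}
\lim_{\ell\to\infty}\ell^2\lambda_A(\ell D)=\min\Big\{\int\nabla u\cdot\sigma_A\nabla u:\ u\in H^1_0(D),\ \|u\|_2=1\Big\}.
\end{equation}

\subsection{Percolation}

A site $v$ is \emph{above} level $t$ if $\omega_v>t$, and \emph{below} it otherwise. This is Bernoulli site percolation with parameter $\PP(\omega_0>t)$. It is critical for $t=0$, and $|\PP(\omega_0>t)-1/2|\approx|t|$ for small $t$. We may assume that the values $\omega_v$ are distinct and nonzero.

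For a site $z$ and $j=2,4$, let $\cA_j^t(z,n)$ be the event that the annulus $\{5<|x-z|<n\}$ is crossed by $j$ disjoint lattice paths which are alternately above and below level $t$. It depends only on the sites of the annulus. For $n\le10$ we let it be the sure event. We use the following known results.

\begin{enumerate}
\item[(P1)] $\PP(\cA^0_2(z,n))\approx n^{-1/4}$ and $\PP(\cA^0_4(z,n))\approx n^{-5/4}$ for $n\ge1$. The exponents are due to Smirnov and Werner \cite{SW}, and the estimates up to constants to Du, Gao, Li and Zhuang \cite{DGLZ}.
\end{enumerate}
By (P1) and Kesten's scaling relation, the correlation length at level $t$ is comparable with $|t|^{-4/3}$. Below this length the arm probabilities are comparable with the critical ones, and beyond it subcritical crossing probabilities decay exponentially; see \cite{Ke} and \cite[Sections 6 and 7]{No}. This gives the next two statements.
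\begin{enumerate}
\item[(P2)] There is $\eps_0>0$ such that, whenever $|t|n^{3/4}\le\eps_0$,
$$
\PP(\cA^t_2(z,n))\le C(1+n)^{-1/4},\qquad\PP(\cA^t_4(z,n))\le C(1+n)^{-5/4}.
$$
\item[(P3)] Let $h>0$ be small. With probability at least $1-C\exp(-cnh^{4/3})$, the annulus $\{n<|x-y|<2n\}$ contains a lattice circuit around $y$ on which $\omega\le h$, and one on which $\omega\ge-h$.
\item[(P4)] In a half-plane bounded by a lattice line, the probability that positive sites cross a half-annulus with radii $1\le m\le n$ is at most $C(m/n)^{3/10}$. Indeed, the half-plane one-arm exponent is $1/3$ \cite{SW}.
\item[(P5)] Let $\Omega$ be a smooth Jordan domain with two marked boundary points. Approximate it by a domain of the lattice $n^{-1}\TT$, and declare one boundary arc positive and the other negative. Parametrize the critical interface between the marked points so that each step takes time $[n^2\PP(\cA_2^0(0,n))]^{-1}$. The resulting curves are equicontinuous in probability as $n\to\infty$. This follows from the theorem of Holden, Li and Sun \cite{HLS}, which builds on \cite{GPS1}: up to a bounded factor in the time scale, they converge in law, as parametrized curves, to $\mathrm{SLE}_6$ in its natural parametrization.
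\end{enumerate}

\section{Chains of large clusters}\label{sec:chain}

Let $\mathbf i=(1,0)$ and $\mathbf j=(1/2,\sqrt3/2)$ generate $\TT$. For an integer $r$ consider the parallelogram
$$
Q=\{s\mathbf i+t\mathbf j:\ 0\le s\le8r,\ 0\le t\le2r\}.
$$
Its long sides are called the bottom and the top. Opposite sides are at least $\sqrt3\,r$ apart. In this section, clusters are taken in the graph formed by the sites of $Q$. A \emph{crossing interface} is a component of $\{\psi_0=0\}\cap Q$ which joins the bottom to the top. Each edge it meets has a positive and a negative endpoint. The positive endpoints form a connected set, and so do the negative ones.

\begin{lem}\label{lem:long}
For each $\theta>0$ there is $c_1>0$ such that for all large $r$, with probability at least $1-\theta$, every crossing interface meets at least $2c_1r^{7/4}$ edges.
\end{lem}
\begin{proof}
Take a smooth convex domain $\Omega$ whose boundary contains the two segments $\{s\mathbf i+t\mathbf j:-1\le s\le9\}$, $t=1/2$ and $t=3/2$. Mark one boundary point to the left of these segments and one to the right. Consider the interface of (P5) with $n=r$, using the signs of $\omega$ inside $r\Omega$.

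A crossing interface of $Q$ contains an arc which runs through the interior of the discrete domain from one boundary arc to the other. For each edge met by this arc, the positive endpoint is joined by positive sites to the positive boundary, and the negative endpoint is joined by negative sites to the negative boundary. Hence the arc is a piece of the interface of (P5). After scaling, its diameter is at least $1/2$. If it meets fewer than $2c_1r^{7/4}$ edges, then by (P1) it is traversed in time at most $Cc_1$. By (P5), this has probability at most $\theta$ when $c_1$ is small and $r$ is large.
\end{proof}

Given $h,\delta>0$, call a site \emph{high} if $\omega_v>4h$ and \emph{low} if $\omega_v<-4h$. Call an edge $vv'$ \emph{strong} if $\omega_v>\delta$ and $\omega_{v'}<-\delta$. We say that $Q$ is \emph{good} if there are clusters $B_0,\dots,B_k$, $k\ge0$, alternately of high and of low sites, such that
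\begin{itemize}
\item each $B_i$ joins two opposite sides of $Q$;
\item $B_0$ meets the left side and $B_k$ meets the right side;
\item for $1\le i\le k$, at least $c_1r^{7/4}$ strong edges join $B_{i-1}$ to $B_i$.
\end{itemize}
This event depends only on the sites of $Q$. We use the same term for images of $Q$ under symmetries of the lattice.

The next proof counts pivotal sites in the manner of Kesten \cite{Ke}; compare also the stability results of \cite{GPS2}.

\begin{prop}\label{prop:good}
For each $\theta>0$ there are $c_1,\delta,\eps>0$ such that $\PP(Q\text{ is good})\ge1-\theta$ whenever $r$ is large and $hr^{3/4}\le\eps$.
\end{prop}
\begin{proof}
We take $\eps\le\eps_0/4$, so that (P2) applies for $|t|\le4h$ and $n\le r$. For large $r$ we have $4h<\delta$.

\emph{Step 1: a chain at level zero.} There are clusters $K_0,\dots,K_k$ of alternating signs with the first two properties above, such that $K_{i-1}$ and $K_i$ lie along the two sides of a crossing interface. Indeed, if positive sites cross $Q$ from left to right, take $k=0$. Otherwise a negative cluster joins the bottom to the top. If a cluster joining the bottom to the top misses the right side, then its right boundary is a crossing interface, and the sites beyond it belong to another cluster joining the bottom to the top. We continue until the right side is reached, and do the same towards the left.

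\emph{Step 2: dangerous sites.} For a site $z\in Q$ let $s(z)=\min\{\dist(z,\partial Q),r/2\}$. Call $z$ \emph{dangerous} if $t=\omega_z\in(0,4h]$, the event $\cA^t_4(z,s(z))$ occurs, and a path of positive sites in $Q$ leads from $z$ to distance $r/2$ from $z$.

If $s=s(z)\le r/20$, then this path crosses a half-annulus with radii $2s+2$ and $r/4$ about the nearest point of $\partial Q$. The half-annulus is disjoint from $B(z,s)$. Conditioning on $\omega_z$ and using (P2) and (P4), we get
$$
\PP(z\text{ is dangerous})\le Ch(1+s)^{-5/4}\Big(\frac{1+s}r\Big)^{3/10}.
$$
For $s>r/20$ the same bound follows from (P2) alone. Summing over $z$, we see that a dangerous site exists with probability at most
$$
Ch\Big(r^{7/10}\sum_{n\le r}(1+n)^{-19/20}+r^2r^{-5/4}\Big)\le Chr^{3/4}\le C\eps.
$$

\emph{Step 3: cores.} Assume that no site is dangerous. Let $K$ be a positive cluster joining two opposite sides of $Q$. We delete the sites with values in $(0,4h]$ one at a time, in increasing order of the values. We claim that at each stage one remaining cluster contains all of $K\cap\partial Q$.

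Suppose that a site $z$ of this cluster is deleted, and let $t=\omega_z$. The rest of the cluster splits into clusters above level $t$, each containing a neighbor of $z$. One of them reaches distance $r/2$ from $z$; call it the main piece. Since $z$ is not dangerous, $\cA^t_4(z,s(z))$ fails. In particular $s(z)>10$, so $z\notin\partial Q$. If another piece reached distance $s(z)$ from $z$, then by duality two paths below level $t$ would separate it from the main piece in the annulus, and $\cA^t_4(z,s(z))$ would occur. Hence the other pieces lie in $B(z,s(z))$ and miss $\partial Q$. This proves the claim.

At the end we obtain a high cluster containing $K\cap\partial Q$, which we call the \emph{core} of $K$. We treat negative clusters symmetrically, at the cost of another event of probability at most $C\eps$.

\emph{Step 4: lost edges.} Let $vv'$ be an edge met by a crossing interface, with $\omega_v>0$. Then $\cA_2^0(v,r/2)$ occurs, and this event is independent of $\omega_v$ and $\omega_{v'}$. So the expected number of such edges which are not strong is at most $C\delta r^{7/4}$.

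Now suppose that the edge is strong, that no site is dangerous, and that $v$ is not in the core of its cluster. Then $v$ was cut off from the main piece by deleting some site $z$ with $t=\omega_z\in(0,4h]$, and $m=|v-z|<s(z)$. The piece containing $v$ and the main piece give the event $\cA_4^t(z,m/2)$. The piece containing $v$ and the negative cluster of $v'$ give $\cA_2^t(v,m/2)$. Given $\omega_z$, these two events are independent. Hence the expected number of such edges is at most
$$
Ch\sum_{v\in Q}\ \sum_{z:\,|z-v|\le r}(1+|z-v|)^{-5/4-1/4}\le Chr^{5/2}\le C\eps r^{7/4}.
$$
The same bound holds for the negative endpoints.

Choose $c_1$ by Lemma~\ref{lem:long}, applied with $\theta/2$. Then choose $\delta$ and $\eps$ so small that, with probability at least $1-\theta/2$, no site of either sign is dangerous and fewer than $c_1r^{7/4}$ edges are lost in Step 4. This is possible by Markov's inequality. On the intersection of the two events, the cores of $K_0,\dots,K_k$ make $Q$ good.
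\end{proof}

\section{Approximate first integrals}\label{sec:test}

The aim of this section is the following result.

\begin{prop}\label{prop:test}
Let $h>0$ be small, let $|e|=1$, and let $(p,q)$ be either $(e,0)$ or $(0,he)$. There are locally Lipschitz $f,g\in\cH$ such that the field
$$
V=q+\nabla g-\psi\,(p+\nabla f)
$$
belongs to $\cH$, and
\begin{equation}\label{testbounds}
\av{|\nabla f|^2}\le Ch^{-10/3},\quad\av{|f||\nabla f|}\le Ch^{-7/3},\quad\av{|V|^2}\le Ch^{16/3},\quad\av{|\nabla V|^2}\le Ch^{10/3}.
\end{equation}
\end{prop}

Since $b\cdot(p+\nabla f)=\diver V^\perp$, the field $V$ measures how far $p\cdot x+f$ is from being a first integral.

We fix $\theta=16^{-801}$, take $c_1,\delta,\eps$ from Proposition~\ref{prop:good}, and put
$$
r=\lfloor(\eps/h)^{4/3}\rfloor\approx h^{-4/3}.
$$
We assume $h$ so small that $r$ is large and $8h<\delta$. A set is called \emph{large} if its diameter is at least $r$.

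\subsection{Flattening the small eddies}

Let $\Sigma$ be the union of all large continua on which $\psi_0$ is constant. It is closed, because such continua may be taken of diameter at most $2r$, and Hausdorff limits of continua are continua. The next construction is a variant of the grain filters of image analysis \cite{CM}.

\begin{lem}\label{lem:w}
There is a stationary function $w$, with Lipschitz constant at most $3$, such that
\begin{enumerate}
\item[(i)] $\min_K\psi_0\le w\le\max_K\psi_0$ on every large continuum $K$; in particular $w=\psi_0$ on $\Sigma$;
\item[(ii)] $w$ is locally constant outside $\Sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
For a bounded Lipschitz function $u$ put
$$
Ou(x)=\sup\{\min\nolimits_Ku:\ K\text{ a large continuum containing }x\}.
$$
Then $Ou\le u$. Attaching the segment $[x,y]$ to $K$ gives
$$
Ou(y)\ge\min\{Ou(x),\ \min\nolimits_{[x,y]}u\}.
$$
It follows that $O$ does not increase the Lipschitz constant, and that $Ou$ is locally constant on $\{Ou<u\}$. We let
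$$
u=O\psi_0,\qquad w=-O(-u).
$$
On a large continuum $K$ we have $w\ge u\ge\min_K\psi_0$ and $w\le\max_Ku\le\max_K\psi_0$. This is (i).

For (ii) it suffices to show that almost every $x$ with $\nabla w(x)\ne0$ lies in $\Sigma$. Gradients of Lipschitz functions agree almost everywhere on the set where the functions agree. So for almost every such $x$ we have $\nabla u(x)\neq0$ and $w(x)=u(x)=\psi_0(x)=t$, where $t$ is none of the values $\omega_v$. The set $\{\psi_0=t\}$ is then a locally finite union of disjoint simple polygonal curves. Suppose that the curve through $x$ is not large. It is then a loop.

Let $G$ be the component of $\{\psi_0>t\}$ which borders this loop. Since $\nabla u(x)\ne0$, there are points arbitrarily near $x$ with $u>t$. Hence $G$ contains a large continuum. Consequently $G$ lies outside the loop, and $u>t$ throughout $G$. Now $G$ contains a Jordan curve $\Gamma$ of diameter less than $r$ which surrounds $x$. Every large continuum containing $x$ meets $\Gamma$, so $w(x)\ge\min_\Gamma u>t$. This is a contradiction.
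\end{proof}

Call a closed lattice triangle \emph{marked} if one of its vertices lies in a large cluster of high sites and another lies in a large cluster of low sites. Here clusters are taken in the whole lattice. We note that
\begin{equation}\label{marked}
\psi_0(y)=w(y)\quad\text{if $y$ lies in a marked triangle and }|w(y)|\le4h.
\end{equation}
Indeed, join $y$ by a segment to the high vertex, and add a large connected set of edges of the high cluster. By (i), $w(y)\ge\min\{\psi_0(y),t\}$ for some $t>4h$, so $w(y)\ge\psi_0(y)$. The low vertex gives the opposite inequality.

\subsection{A coordinate along the large streamlines}

Let $M$ be the union of the marked triangles. Define
$$
W=\mathbf 1_M+\frac{r^2}h\,\mathbf 1_{\{|w|\ge3h\}}.
$$
The \emph{cost} of a polygonal path is the integral of $W$ along it with respect to length. Let $d(y,y')$ be the infimum of the costs of paths from $y$ to $y'$.

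\begin{lem}\label{lem:cost}
A path in a good parallelogram which joins its two long sides costs at least $cr^{7/4}$.
\end{lem}
\begin{proof}
If $|w(y)|>4h$ at a point $y$ of the path, then $|w|\ge3h$ on $B(y,h/3)$, and the cost is at least $r^2/3$. So assume that $|w|\le4h$ on the path. We regard $B_0,\dots,B_k$ as unions of edges. By Lemma~\ref{lem:w}(i), the path misses all of them.

For some $i$ the path meets \emph{every} strong edge between $B_{i-1}$ and $B_i$. Otherwise we could choose a missed edge for each $i$. These edges and the clusters would join the left side to the right side without meeting the path, which is impossible.

The two triangles at such an edge are marked. At a point $y$ where the path meets the edge, \eqref{marked} gives $|\psi_0(y)|\le4h<\delta/2$. So $y$ is at distance at least $\delta/6$ from both endpoints, and $B(y,\delta/10)$ lies in the open rhombus formed by the two triangles. The path has length at least $\delta/10$ in this disc. No point lies in more than three such rhombi. Hence the cost is at least $c_1\delta r^{7/4}/30$.
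\end{proof}

\begin{lem}\label{lem:R}
There is a constant $c_2>0$ with the following property. For every $y\in\RR^2$ there is a random variable $R(y)\ge r$, determined by the sites outside $B(y,r)$, such that $\EE R(y)^2\le Cr^2$ and
\begin{enumerate}
\item[(i)] $d(y,y')\ge c_2r^{3/4}|y-y'|$ whenever $|y-y'|\ge R(y)$;
\item[(ii)] if $|w(y)|>h$, then the component of $\{|w|>h\}$ containing $y$ lies in $B(y,R(y))$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i) we use a Peierls argument. Put $\|s\mathbf i+t\mathbf j\|=\max\{|s|,|t|\}$, and tile the plane by the cells $\{\|x-z\|\le r/2\}$, $z\in r\TT$. The annulus $\{2r\le\|x-z\|\le4r\}$ is a union of four copies of $Q$. Call the cell of $z$ good if all four are good. This has probability at least $1-4\theta$. A path across the annulus joins the long sides of one of the copies within that copy. If the cell is good, the path therefore costs at least $cr^{7/4}$ inside the annulus.

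Fix a cell containing $y$, and let $n\ge8000$. A path from $y$ to a point $y'$ with $\|y-y'\|\ge(n+1)r$ visits a sequence of $n+1$ distinct cells which starts with the fixed one, and in which consecutive cells touch. There are at most $8^n$ such sequences. From each we select, by a deterministic rule, $m=\lceil n/400\rceil$ cells whose centers are at $\|\cdot\|$-distance at least $10r$ from each other and from the first center. This is possible because each center excludes at most $19^2$ cells.

The annuli of the selected cells are disjoint and lie outside $B(y,r)$. So the probability that, for some sequence, at least half of the selected cells fail to be good is at most
$$
8^n\,2^m(4\theta)^{m/2}\le2^{-n}.
$$
Let $n_*\ge8000$ be the least integer such that this happens for no $n\ge n_*$. It has an exponential tail. If $n\ge n_*$, the path crosses at least $m/2$ disjoint annuli of good cells, and costs at least $cnr^{7/4}$. Thus (i) holds as soon as $R(y)\ge Crn_*$.

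For (ii), let $k_*\ge1$ be the least integer for which the annulus $\{k_*r<|x-y|<2k_*r\}$ contains the two circuits of (P3). It has an exponential tail because $rh^{4/3}\approx1$. By Lemma~\ref{lem:w}(i), $w\le h$ on one circuit and $w\ge-h$ on the other. On the component in (ii) the function $w$ has constant sign, so one of the circuits encloses it. We take $R(y)=Cr(n_*+k_*)$.
\end{proof}

We now define two approximations of the linear function $e\cdot y$. The first is
$$
X(y)=\inf_{y'}\Big\{e\cdot y'+\frac{d(y,y')}{c_2r^{3/4}}\Big\}.
$$
For the second, if $|w(y)|>h$, let $Y(y)$ be the infimum of $e\cdot y'$ over the component of $\{|w|>h\}$ containing $y$. Elsewhere let $Y(y)=e\cdot y$. The fields $X(y)-e\cdot y$ and $Y(y)-e\cdot y$ are stationary. By Lemma~\ref{lem:R},
\begin{equation}\label{XY}
|X(y)-e\cdot y|\le R(y),\qquad|Y(y)-e\cdot y|\le R(y).
\end{equation}
The triangle inequality gives $|X(y)-X(y')|\le Cr^{-3/4}d(y,y')$. Both sets in the definition of $W$ are closed, so $W\le W(y)$ near $y$. Hence
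\begin{equation}\label{lipX}
X\text{ has Lipschitz constant at most }Cr^{-3/4}W(y)\text{ near each point }y.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:test}}

\emph{The active layer.} For $y\in\RR^2$ let $z_y$ be a nearest site, and consider the event
$$
S(y)=\{|\psi_0(y)|\le4h\}\cap\cA_2^{\psi_0(y)}(z_y,r/3).
$$
The variable $\psi_0(y)$ is a convex combination of the values at three sites, which do not belong to the annulus of the arm event. One coefficient is at least $1/3$, so $\psi_0(y)$ has a bounded density. Conditioning on these three values and using (P2), we get
\begin{equation}\label{PS}
\PP(S(y))\le Chr^{-1/4},\qquad\text{and $S(y)$ is independent of }R(y).
\end{equation}
Up to a null event, $S(y)$ occurs whenever $|\psi_0(y)|\le4h$ and one of the following holds:
\begin{enumerate}
\item[(a)] $y$ is within distance $1$ of a marked triangle;
\item[(b)] $y\in\Sigma$.
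\end{enumerate}
In case (a) the high and the low cluster supply the two arms. In case (b), almost surely no site of the annulus has the value $\psi_0(y)$. A level line of this value then crosses the annulus, and the sites on its two sides supply the arms.

\emph{Smoothing.} Put $\bar w=w\circ\Theta$ and $\bar Y=Y\circ\Theta$. Choose $c_3>0$ so that $|\Theta(x)-\Theta(x')|<h/3$ when $|x-x'|\le c_3h$. Let $\bar X$ be the convolution of $X\circ\Theta$ with a standard mollifier of radius $c_3h$. In what follows, $R$ and $S$ are evaluated at $y=\Theta(x)$. We claim that
\begin{equation}\label{barX}
|\bar X-\bar Y|\le CR,\qquad|\nabla\bar X|+h|\nabla^2\bar X|\le Cr^{-3/4}\mathbf 1_S\qquad\text{where }|\bar w|\le2h.
\end{equation}
Indeed, if $|\bar w(x)|\le2h$, then $|\bar w|<3h$ on $B(x,c_3h)$. By \eqref{lipX}, we have $|\nabla(X\circ\Theta)|\le Cr^{-3/4}$ on this disc. Together with \eqref{XY}, this gives \eqref{barX} without the factor $\mathbf 1_S$. Moreover, the gradient vanishes on the disc unless $\Theta(x')\in M$ for some $x'$ in it. In that case \eqref{marked} gives $|\psi(x')|<3h$. So $|\psi(x)|<4h$, and $S$ occurs by (a).

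\emph{The test functions.} Fix $\chi\in C_c^\infty((-2,2))$ equal to $1$ near $[-1,1]$. If $(p,q)=(e,0)$, let $\Phi(t)=t\chi(t/h)$. If $(p,q)=(0,he)$, let $\Phi(t)=-h\chi(t/h)$. Put
$$
a(t)=\Phi'(t),\qquad k(t)=t\Phi'(t)-\Phi(t).
$$
These functions vanish for $|t|\ge2h$ and are constant near $[-h,h]$. They satisfy
$$
k'(t)=ta'(t),\qquad(p,q)=(a(0)e,\,k(0)e),\qquad|a|+h|a'|+|k|/h\le C.
$$
We define the stationary fields
\begin{align*}
f&=a(0)(\bar Y-e\cdot x)+a(\bar w)(\bar X-\bar Y),\\
g&=k(0)(\bar Y-e\cdot x)+k(\bar w)(\bar X-\bar Y).
\end{align*}
Near a point where $|\bar w|\le h$, the function $\bar Y$ cancels from these formulas. Near any other point it is constant. Hence $f$ and $g$ are locally Lipschitz, and almost everywhere
\begin{align*}
p+\nabla f&=a(\bar w)\nabla\bar X+a'(\bar w)(\bar X-\bar Y)\nabla\bar w,\\
q+\nabla g&=k(\bar w)\nabla\bar X+\bar w\,a'(\bar w)(\bar X-\bar Y)\nabla\bar w.
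\end{align*}
By Lemma~\ref{lem:w}, $\nabla\bar w(x)\ne0$ implies $\Theta(x)\in\Sigma$ and $\bar w(x)=\psi(x)$. Therefore the terms with $\nabla\bar w$ cancel in $V$:
$$
V=\big(k(\bar w)-\psi a(\bar w)\big)\nabla\bar X.
$$
For the same reason the scalar factor here has gradient $-a(\bar w)\nabla\psi$, which is bounded. On $S$ the factor itself is at most $Ch$ in absolute value. By (b), $S$ occurs wherever $a'(\bar w)\nabla\bar w\ne0$. Using \eqref{XY} and \eqref{barX}, we conclude that
$$
|f|+|g|\le CR,\qquad|\nabla f|+|\nabla g|\le C+Ch^{-1}R\,\mathbf 1_S,\qquad|V|+h|\nabla V|\le Chr^{-3/4}\mathbf 1_S.
$$
By \eqref{PS} and $\EE R^2\le Cr^2$, we obtain $f,g,V\in\cH$ and
$$
\av{|\nabla f|^2}\le Ch^{-1}r^{7/4},\qquad\av{|f||\nabla f|}\le Cr^{7/4},\qquad\av{|V|^2}+h^2\av{|\nabla V|^2}\le Ch^3r^{-7/4}.
$$
Since $r^{7/4}\approx h^{-7/3}$, this is \eqref{testbounds}.\qed

\section{Proof of Theorems~\ref{thm1} and~\ref{thm2}}\label{sec:proof}

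From now on $A$ is large and $h=A^{-3/(3\alpha+7)}$, so that
\begin{equation}\label{balance}
h^{-\alpha-4/3}=A^2h^{\alpha+10/3}=Ah=A^\gamma.
\end{equation}

\subsection{The Laplacian}

Let $\alpha=2$ and $|e|=1$, and let $E$, $J$ be as in Section~\ref{sec:stat}. The fields $J$ and $E^\perp$ are divergence-free. So for $f,g\in\cH$ and $p,q\in\RR^2$,
$$
\av{J\cdot(p+\nabla f)}=\av J\cdot p,\qquad\av{E^\perp\cdot(q+\nabla g)}=e^\perp\cdot q.
$$
We add $A$ times the second identity to the first. With $V$ defined as in Proposition~\ref{prop:test}, this gives
\begin{equation}\label{var}
\begin{aligned}
\av J\cdot p+Ae^\perp\cdot q&=\av{E\cdot(p+\nabla f)}+A\av{E^\perp\cdot V}\\
&\le(e\cdot\sigma_Ae)^{1/2}\Big(\av{|p+\nabla f|^2}^{1/2}+A\av{|V|^2}^{1/2}\Big).
\end{aligned}
\end{equation}
This is a form of the variational principles of \cite{FP1,FP2}. For the fields of Proposition~\ref{prop:test}, the last bracket is at most $CA^{5/13}$.

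The choice $(p,q)=(e,0)$ and \eqref{sigma} give $e\cdot\sigma_Ae\le CA^{10/13}$. The choice $(p,q)=(0,he^\perp)$ gives
$$
A^{10/13}=Ah\le C(e\cdot\sigma_Ae)^{1/2}A^{5/13},
$$
which is the lower bound. For bounded $A\geq1$ it is enough to note that $1\le e\cdot\sigma_Ae\le(1+A)^2$, by \eqref{sigma} and by \eqref{var} with $f=g=0$. This proves Theorem~\ref{thm2}.

Since $\ell^2\lambda_0(\ell D)=\lambda_0(D)$, Theorem~\ref{thm1} for $\alpha=2$ follows from Theorem~\ref{thm2} and \eqref{homog}.

\subsection{The fractional Laplacian: preparation}

Let $1<\alpha<2$, so that $\tau=\ell^{\alpha-2}\to0$. We fix $A$, and $o(1)$ refers to the limit $\ell\to\infty$. Put $\mu_0=\lambda_0(D)$ and $\mu=\ell^\alpha\lambda_A(\ell D)$. Let $\phi_0$ and $\phi$ be the corresponding positive eigenfunctions on $D$, normalized by $\|\phi_0\|_2=1$ and $(\phi,\phi_0)=1$. Both belong to $H^1_0(D)$. We write
$$
u=\phi-\phi_0,\qquad s_\ell=\frac{\mu-\mu_0}\tau,\qquad t_\ell=\frac{\cE^\alpha(u)}\tau.
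$$
Then $s_\ell=\ell^2[\lambda_A(\ell D)-\lambda_0(\ell D)]$ is the quantity in Theorem~\ref{thm1}.

We shall use the estimate
\begin{equation}\label{sector}
\Big|\int\psi_\ell\nabla^\perp v\cdot\nabla v'\Big|\le C\tau^{-1/2}\cE^\alpha(v)^{1/2}\|\nabla v'\|_2,\qquad v,v'\in H^1_0(D).
\end{equation}
To prove it, write $v=v_1+v_2$, where $v_1$ has frequencies $|\xi|\le\ell$ and $v_2$ has frequencies $|\xi|>\ell$. Then $\|\nabla v_1\|_2^2+\ell^2\|v_2\|_2^2\le\tau^{-1}\cE^\alpha(v)$. For $v_1$ use $|\psi_\ell|\le1$. For $v_2$ integrate by parts and use $|\nabla(\psi_\ell)|\le C\ell$.

\begin{lem}\label{lem:st}
For all large $\ell$ we have $ct_\ell\le s_\ell\le t_\ell\le CA^2$, and
\begin{equation}\label{s}
s_\ell=-A\int\psi_\ell\nabla^\perp\phi\cdot\nabla\phi_0.
\end{equation}
\end{lem}
\begin{proof}
We first show that $\mu\to\mu_0$. Let $F_\ell\to F$ weakly in $L^2(D)$. Testing \eqref{weak} with $G_\ell F_\ell$ shows that $\cE^\alpha(G_\ell F_\ell)$ is bounded, so these functions are precompact in $L^2(D)$. By \eqref{sector}, the drift term in \eqref{weak} is $O(\tau^{1/2})$ for each test function. Hence $G_\ell F_\ell\to G_DF$ in $L^2(D)$, where $G_D$ is the Green operator of $\Delta^{\alpha/2}$. It follows that $\|G_\ell-G_D\|\to0$, and so $\mu\to\mu_0$.

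Testing the equation for $\phi$ with $\phi$ gives $\mu(1+\|u\|_2^2)=\mu_0+\cE^\alpha(u)$, because $u\perp\phi_0$. Let $\mu_1>\mu_0$ be the second Dirichlet eigenvalue of $-\Delta^{\alpha/2}$ on $D$. Then $\|u\|_2^2\le\cE^\alpha(u)/\mu_1$, and therefore
$$
(1-\mu/\mu_1)\,t_\ell\le s_\ell\le t_\ell.
$$
Testing with $\phi_0$ gives \eqref{s}. In \eqref{s} we may replace $\phi$ by $u$, so \eqref{sector} yields $s_\ell\le CAt_\ell^{1/2}$. Thus $t_\ell\le CA^2$.
\end{proof}

\begin{lem}\label{lem:main}
Let $(p,q)$ be as in Proposition~\ref{prop:test}, and let $\zeta\in C_c^\infty(D)$. Almost surely,
$$
A\Big|\int\zeta\,(q-\psi_\ell\,p)\cdot\nabla^\perp\phi\Big|\le C\|\zeta\|_2\Big((A^\gamma t_\ell)^{1/2}+h^{5/3}A^\gamma\Big)+o(1).
$$
\end{lem}
\begin{proof}
Take $f,g,V$ from Proposition~\ref{prop:test}. We begin with their fractional energies. For real $x,x'$ we have $(x-x')^2\le2\big|x|x|-x'|x'|\big|$. Hence $\av{|f(\cdot+y)-f|^2}\le4|y|\av{|f||\nabla f|}$. Together with \eqref{incr} and \eqref{testbounds}, this gives
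$$
\av{|f(\cdot+y)-f|^2}\le Ch^{-7/3}\min\{|y|^2/h,\ |y|\},\qquad\av{|V(\cdot+y)-V|^2}\le Ch^{10/3}\min\{|y|^2,h^2\}.
$$
We integrate the first bound against $\nu_\alpha$, using $\alpha>1$, and the second against $\nu_{2-\alpha}$. By \eqref{balance},
\begin{equation}\label{frac}
[f]_\alpha+A^2[V]_{2-\alpha}\le Ch^{-\alpha-4/3}+CA^2h^{\alpha+10/3}\le CA^\gamma.
\end{equation}
Next, Plancherel's theorem and Lemma~\ref{lem:loc} show that for a vector field $U\in\cH$ and $\zeta'\in C_c^\infty(D)$,
\begin{equation}\label{dual}
\Big|\int\zeta'U_\ell\cdot\nabla^\perp u\Big|\le\cE^{2-\alpha}(\zeta'U_\ell)^{1/2}\cE^\alpha(u)^{1/2}\le\|\zeta'\|_2\big(2[U]_{2-\alpha}\,t_\ell\big)^{1/2}+o(1).
\end{equation}

Now put $v=\ell^{-1}\zeta f_\ell$. Subtracting the equations for $\phi$ and $\phi_0$, we get
$$
A\int\psi_\ell\nabla^\perp\phi\cdot\nabla v=\tau^{-1}\cE^\alpha(u,v)-\tau^{-1}(\mu u+\tau s_\ell\phi_0,\,v).
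$$
By Lemma~\ref{lem:st}, $\|\mu u+\tau s_\ell\phi_0\|_2=O(\tau^{1/2})$. Also $\|v\|_2=O(\ell^{-1})$, so the last term is $O(\ell^{-\alpha/2})$. Since $\tau^{-1}\cE^\alpha(v)=\ell^{-\alpha}\cE^\alpha(\zeta f_\ell)$, Lemma~\ref{lem:loc} and \eqref{frac} give
\begin{equation}\label{left}
A\Big|\int\psi_\ell\nabla^\perp\phi\cdot\nabla v\Big|\le C\|\zeta\|_2(A^\gamma t_\ell)^{1/2}+o(1).
\end{equation}
On the other hand, by the definition of $V$,
$$
\psi_\ell\nabla v=\zeta(q-\psi_\ell\,p)-\zeta V_\ell+\nabla(\ell^{-1}\zeta g_\ell)+\ell^{-1}(\psi f-g)_\ell\nabla\zeta.
$$
We integrate this against $\nabla^\perp\phi=\nabla^\perp\phi_0+\nabla^\perp u$. The third term gives zero. The fourth gives $O(\ell^{-1})$, by \eqref{dual} and the ergodic theorem, because $\psi f-g\in\cH$. For the second term, \eqref{dual} and \eqref{frac} give
$$
A\Big|\int\zeta V_\ell\cdot\nabla^\perp\phi\Big|\le C\|\zeta\|_2(A^\gamma t_\ell)^{1/2}+A\|\zeta\|_2\av{|V|^2}^{1/2}\|\nabla\phi_0\|_2+o(1).
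$$
Finally $A\av{|V|^2}^{1/2}\le CAh^{8/3}=Ch^{5/3}A^\gamma$. Combining this with \eqref{left} proves the lemma.
\end{proof}

\subsection{Proof of the lower bound \eqref{lower}}

Fix a unit vector $e$ and a function $\zeta\in C_c^\infty(D)$, both independent of $A$, such that $\int\zeta\,e\cdot\nabla^\perp\phi_0=1$. Since $\|u\|_2\to0$, integration by parts shows that $\int\zeta\,e\cdot\nabla^\perp\phi\to1$. Lemma~\ref{lem:main} with $(p,q)=(0,he)$ gives
$$
A^\gamma=Ah\le C(A^\gamma t_\ell)^{1/2}+Ch^{5/3}A^\gamma+o(1).
$$
For large $A$ we have $Ch^{5/3}\le1/2$, and so $\liminf t_\ell\ge cA^\gamma$. By Lemma~\ref{lem:st}, the same holds for $s_\ell$.

\subsection{Proof of the upper bound \eqref{upper}}

Choose $\phi_1\in C_c^\infty(D)$ with $\|\nabla(\phi_1-\phi_0)\|_2\le A^{-2}$. By \eqref{s}, \eqref{sector} and the bound $t_\ell\le CA^2$,
$$
s_\ell\le A\Big|\int\psi_\ell\nabla^\perp\phi\cdot\nabla\phi_1\Big|+C.
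$$
For $i=1,2$ we apply Lemma~\ref{lem:main} with $q=0$, with $p$ the $i$-th Cartesian unit vector, and with $\zeta=\partial_i\phi_1$. Adding the two estimates and using $t_\ell\le Cs_\ell$, we obtain
$$
s_\ell\le C(A^\gamma s_\ell)^{1/2}+CA^\gamma+o(1).
$$
Hence $\limsup s_\ell\le CA^\gamma$, and Theorem~\ref{thm1} is proved.\qed

\end{document}
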